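\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\def\bbr{\mathbb{R}}
\def\bbt{\mathbb{T}}
\def\bbx{\mathbb{X}}
\def\rmi{\mathrm{i}}
\def\tr{\mathrm{tr\,}}
\def\ran{\mathrm{ran\,}}
\def\re{\mathrm{Re\,}}
\def\im{\mathrm{Im\,}}
\def\loc{\mathrm{loc}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\pf{\noindent{\bf Proof:} }
\def\qed{\qquad$\blacksquare$\medskip}

\begin{document}
\title{Generalized Heisenberg Ferromagnet Hierarchies\\ on Flag Manifolds. Sharp Global Well-Posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Cauchy problem for Valchev's generalized Heisenberg ferromagnet equation under the Hermitian reduction, and for its whole hierarchy on an arbitrary flag manifold. The flow of order $k\geq2$ is globally well posed in $H^s$ for $s\geq(k-1)/2$, on the line and on the circle, with unconditional uniqueness. On the circle it is ill posed for every smaller $s$. For the original equation the threshold is the scaling-critical space $H^{1/2}$. The data may be large and the dispersion may be degenerate.
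\end{abstract}

\section{Introduction}

The Heisenberg ferromagnet equation
\begin{equation}
\rmi S_t=\frac12[S,S_{xx}],\qquad S^2=I,\label{hf}
\end{equation}
is the basic integrable model with a Lax pair in pole gauge \cite{zt}. Valchev \cite{v1} proved that a zero curvature representation also exists for the matrix equation
\begin{equation}
\rmi S_t=a[S,S_{xx}]+\frac{3a}{2}\left(S^2S_xS\right)_x-b\left[S^2,S_x\right]_x,\qquad S^3=S,\label{ghf}
\end{equation}
which he called the generalized Heisenberg ferromagnet equation (GHF). We shall study it for Hermitian $S$ and real $a,b$.

Earlier work falls into two groups. The first is mainly algebraic. The case $a=0$ goes back to \cite{gmv}, special solutions of (\ref{ghf}) are found in \cite{v2}, and the Lax pair is extended to the constraint $S^3=pS^2+qS$ in \cite{v3}. Hierarchies of smooth curve flows on compact adjoint orbits were constructed by Terng and Thorbergsson \cite{tt}.

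The second group concerns the Cauchy problem. For the sphere, (\ref{hf}) has global weak solutions in $H^1$ \cite{ssb} and is globally well posed in $H^2$ \cite{csu,rrs}. Periodic $H^1$ solutions are unique in a suitable class \cite{cet}; see \cite{bltv} for a recent account. Jerrard and Smets \cite{js} showed that the periodic flow is discontinuous in the weak topology of $H^{1/2}$. On the line, the gauge equivalent cubic Schr\"odinger equation is well posed in the range that corresponds formally to $s>1/2$ \cite{hkv}. For Grassmannians, global solutions with smooth decaying data are due to Terng and Uhlenbeck \cite{tu}, and fourth order flows of closed curves were solved locally in time, at high regularity, in \cite{ono}. Well-posedness in $H^{1/2}$ is known for the half-wave maps equation \cite{gl}, a different and nonlocal model.

These results do not cover (\ref{ghf}). In general its target is not a symmetric space, and its linearization has three dispersion coefficients, $a-b$, $a+b$ and $a/2$, any of which may vanish. We know of no published well-posedness theorem for it.

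Our main result, Theorem \ref{main}, turns the Lax representation of \cite{v1} into a solution of the Cauchy problem, for any real spectrum of $S$ and any order $k\geq2$ of the flow. It gives global existence, unconditional uniqueness and continuous dependence in $H^s$ for $s\geq(k-1)/2$. Theorem \ref{sharp} shows that this range is exact on the circle.

The proof uses no dispersive estimate. Approximating a flow by flows generated by the resolvent, on equicontinuous sets, is the idea of Killip and Vi\c{s}an \cite{kv}. Our conserved quantities are modelled on those of \cite{kt,kvz}. We replace the approximating flows by products of Darboux transformations \cite{zs}, which were used as time steps for the smoke ring flow in \cite{hof,psw}. These transformations act on every weak solution, and this yields uniqueness.

Section \ref{hier} introduces the hierarchy and its weak solutions. Section \ref{resol} studies the resolvent, and Section \ref{darb} the Darboux transformations. The main theorem is proved in Section \ref{gwp}. Section \ref{red} treats reductions and sharpness, and Section \ref{concl} concludes.

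\section{Generalized Heisenberg Ferromagnet Hierarchy}\label{hier}

Let $\Sigma$ be a real diagonal $n\times n$-matrix with nonincreasing entries and distinct eigenvalues $\mu_1>\dots>\mu_d$, $d\geq2$. Its unitary orbit $\cO$ is a flag manifold. The spectral projectors $\Pi_p$ of $S\in\cO$ are polynomials in $S$. For $1\leq j<d$ we set
\[E_j=\Pi_1+\dots+\Pi_j,\qquad r_j=\tr E_j,\qquad \nu_j=(\mu_j+\mu_{j+1})/2 .\]
We write $P^\perp=I-P$, and $\dag$ or ``h.c.'' for Hermitian conjugation. Fix a real function $f$ on the spectrum and put $f_j=f(\mu_j)-f(\mu_{j+1})$. The following construction is essentially known \cite{tt}; we need it in this form.

\begin{theo}\label{formal}
For smooth $S$ with values in $\cO$ there is a unique formal series $\mathsf R_j=\sum_{l\geq0}R_{j,l}\lambda^{-l}$ with
\begin{equation}
\partial_x\mathsf R_j=-\rmi\lambda[S,\mathsf R_j],\qquad \mathsf R_j^2=\mathsf R_j,\qquad R_{j,0}=E_j(S).\label{form}
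\end{equation}
Each $R_{j,l}$ is Hermitian and is a polynomial in $S,S_x,\ldots$ with $l$ derivatives in every monomial. Let $F=\sum F_l\lambda^{-l}=f(\mu_d)I+\sum_jf_j\mathsf R_j$. Then
\begin{equation}
S_t=\partial_xF_{k-1}(S)\label{flow}
\end{equation}
is the zero curvature condition of the pair
\[L(\lambda)=\rmi\partial_x-\lambda S,\qquad A(\lambda)=\rmi\partial_t-V(\lambda),\qquad V(\lambda)=\sum_{l=0}^{k-1}\lambda^{k-l}F_l .\]
\end{theo}

\pf Omitting $j$, we get from (\ref{form})
\[[S,R_l]=\rmi\partial_xR_{l-1},\qquad R_l-ER_l-R_lE=\sum_{0<p<l}R_pR_{l-p}.\]
The first relation determines $\Pi_pR_l\Pi_q$ for $p\neq q$, and the second determines $ER_lE$ and $E^\perp R_lE^\perp$. This proves uniqueness and the polynomial form. The series with coefficients $R_l^\dag$ also solves (\ref{form}), so $R_l^\dag=R_l$.

For existence write $S=g\Sigma g^\dag$ with $g$ unitary, and let $Q=g^\dag g_x$. For $\varphi=g^\dag\psi$ the equation $L\psi=0$ becomes $\varphi_x=-(\rmi\lambda\Sigma+Q)\varphi$. Label the first $r_j$ coordinates by $+$ and the others by $-$. The graph $\varphi_-=Y\varphi_+$ is invariant if
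\begin{equation}
Y_x=\rmi\lambda(Y\Sigma_+-\Sigma_-Y)-Q_{-+}-Q_{--}Y+YQ_{++}+YQ_{+-}Y.\label{ric}
\end{equation}
The spectra of $\Sigma_\pm$ are disjoint, so (\ref{ric}) has a formal solution $Y=O(1/\lambda)$. There is likewise an invariant graph over the $-$ coordinates. The projector onto the first graph along the second, conjugated by $g$, solves (\ref{form}). Finally,
\begin{equation}
V_x+\rmi\lambda[S,V]=\lambda\,\partial_xF_{k-1},\label{zc}
\end{equation}
so that $[L,A]=\rmi\lambda(S_t-\partial_xF_{k-1})$.\qed

\begin{rem}
For $k=2$ the flux is
\[F_1=\rmi\sum_{p\neq q}\frac{f(\mu_p)-f(\mu_q)}{(\mu_p-\mu_q)^2}\,\Pi_pS_x\Pi_q .\]
Take the spectrum $\{1,0,-1\}$ and $f(\mu)=b\mu^2-a\mu$. Comparing blocks shows that (\ref{flow}) is then exactly (\ref{ghf}).
\end{rem}

Let $\bbx$ be $\bbr$ or $\bbt=\bbr/2\pi\mathbb Z$. Functions on $\bbt$ are viewed as periodic functions on $\bbr$, and their frequency integrals are sums. We denote the norm of $L^p(\bbx)$ by $\|\cdot\|_p$, and set $\Delta_hu=u(\cdot+h)-u$ and $\langle u,\phi\rangle=\int_\bbr\tr(u\phi)\,dx$. Let $Z^s$ be the space of bounded functions with $u_x\in H^{s-1}(\bbx)$.

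\begin{defi}
For $s\geq1/2$, $\cH^s$ is the set of $\cO$-valued elements of $Z^s$, with the metric $\|S_x-S'_x\|_{H^{s-1}}+\|S-S'\|_{L^2(0,1)}$. A set $K\subset\cH^s$ is called tame if
\[\sup_{S\in K}\int_{|\xi|\geq\Lambda}(1+\xi^2)^{s-1}|\widehat{S_x}|^2d\xi\]
is finite for $\Lambda=0$ and tends to zero as $\Lambda\to\infty$.
\end{defi}

On the circle $\cH^s=H^s(\bbt;\cO)$. On the line no limits at infinity are prescribed. Compact sets are tame. The closure of a tame set in $L^2_\loc$ is tame and is compact in $H^s_\loc$. On it, the topologies of $H^s_\loc$, $L^2_\loc$ and distributions therefore agree. We shall measure oscillation by
\begin{equation}
\cN_\kappa(S)=\frac\kappa4\int_\bbr e^{-\kappa|h|}\|\Delta_hS\|_2^2\,dh=\int\frac{|\widehat{S_x}|^2}{\kappa^2+\xi^2}\,d\xi .\label{N}
\end{equation}
We have $\|\Delta_hS\|_2^2\leq C(1+\kappa^2h^2)\cN_\kappa$, and $\kappa\cN_\kappa\to0$ uniformly on tame sets as $\kappa\to\infty$.

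The following standard facts will be used \cite{rs,bn}. The space $Z^s$ is an algebra, stable under smooth functions. These operations respect convergence in $H^s_\loc$ with bounded supremum norms. For $s>1/2$, elements of $Z^s$ are multipliers of $H^\sigma$, $0\leq\sigma\leq s$. Mollifying $S\in\cH^s$ and projecting onto $\cO$ gives smooth maps, bounded in $\cH^s$, whose difference from $S$ tends to zero in $L^2$ and in $H^s_\loc$.

\begin{lem}\label{corr}
Let $2s$ and $m$ be positive integers and $u_0,\dots,u_m\in H^s(\bbr)\cap L^\infty$. The function $\mathcal I(h)=\int\prod_iu_i(x+h_i)\,dx$ has bounded continuous derivatives up to order $2s$, and
\[\|\mathcal I\|_{C^{2s}}\leq C\prod_i\left(\|u_i\|_{H^s}+\|u_i\|_\infty\right).\]
If the $u_i$ converge in $H^s$ and stay bounded in $L^\infty$, then $\mathcal I$ converges in $C^{2s}$.
\end{lem}

\pf Let $\mathcal I_q$ be obtained by truncating every factor smoothly to frequencies $|\xi|\lesssim2^q$. Then $\mathcal I_q-\mathcal I_{q-1}$ is a sum of terms having one factor at frequency $\simeq2^q$. The frequencies add up to zero, so after a second telescoping each term has another such factor. Estimate these two in $L^2$ and the others in $L^\infty$. The spectrum in $h$ lies in a ball of radius $C2^q$, so Bernstein's inequality gives
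\[\|\mathcal I_q-\mathcal I_{q-1}\|_{C^{2s}}\leq C(\|u\|_\infty)\,2^{2sq}\sum_i\int_{|\xi|\simeq2^q}|\hat u_i|^2d\xi .\]
This is summable in $q$, with uniformly small tails along convergent sequences. Each $\mathcal I_q$ depends continuously on the factors. The stated bound follows by homogeneity.\qed

Put $s_k=(k-1)/2$. For $l\leq k-1$, each monomial of $\langle R_{j,l}(S),\phi\rangle$ is, after a cutoff, a derivative of order $l$ of a function $\mathcal I$ at $h=0$. Hence the pairing extends uniquely from smooth maps to $S\in\cH^{s_k}$. By a partition of unity, $\phi$ may be any function whose local $H^{s_k}\cap L^\infty$ norms decay exponentially. The pairing is continuous when $S$ and $\phi$ converge in $H^{s_k}_\loc$ with uniform bounds. Products such as $uF_lv$ are defined by moving $u,v$ onto $\phi$.

\begin{defi}\label{sol}
A solution of (\ref{flow}) is a map $t\mapsto S(t)\in\cH^{s_k}$ that is continuous in $L^2_\loc$, has tame range on compact time intervals, and satisfies
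\begin{equation}
\frac{d}{dt}\langle S,\phi\rangle=-\langle F_{k-1}(S),\phi_x\rangle,\qquad\phi\in C_c^\infty(\bbr).\label{weak}
\end{equation}
\end{defi}

This class contains every distributional solution that is continuous with values in $\cH^{s_k}$.

\section{Resolvent of the Scattering Operator}\label{resol}

In this section $j$ is fixed and mostly omitted. Let $\Gamma=\{z:|z|\geq1,\ |\re z|\leq|\im z|\}$. We call $z\in\Gamma$ admissible for $S$ if $|z|\,\cN_{|z|}(S)<\epsilon_0$, where $\epsilon_0>0$ is small and depends only on $\cO$. We write $\kappa=|z|$, $\varsigma=\mathrm{sgn}\,\im z$ and $\mathcal L_z=\partial_x+\rmi z(S-\nu_j)$. The next lemma is a form of the roughness of exponential dichotomies \cite{cop}.

\begin{lem}\label{dich}
For admissible $z$ the operator $\mathcal L_z$ has a unique Green function with $|\cG(x,y)|\leq Ce^{-c\kappa|x-y|}$, where $c,C$ depend only on $\cO$. Let $\cG(x,x)$ be the mean of its one-sided limits. Then
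\[R(x;z)=\tfrac12I-\varsigma\,\cG(x,x)\]
is a projector of rank $r_j$. Its range consists of the values of the solutions of $\mathcal L_z\psi=0$ that are bounded as $\varsigma x\to-\infty$. Moreover, $R_x=-\rmi z[S,R]$ and $R(\bar z)=R(z)^\dag$.
\end{lem}

\pf On each interval $J$ of length $1/\kappa$ we have $\kappa^2\iint_{J\times J}|S(x)-S(y)|^2\leq C\epsilon_0$. So the mean $S^\circ(y)$ of $S$ over $[y,y+1/\kappa]$ is within $C\sqrt{\epsilon_0}$ of $\cO$, and
\[\kappa\int_J|S-S^\circ(y)|\,dx\leq C\sqrt{\epsilon_0}\,(1+\kappa\,\mathrm{dist}(y,J)).\]
Let $\cG^0(x,y)$ be the decaying Green function with $S$ frozen at $S^\circ(y)$. This matrix is Hermitian with spectrum away from $\nu_j$, so $|\cG^0|\leq Ce^{-2c\kappa|x-y|}$. We have $\mathcal L_z\cG^0=\delta(x-y)+\mathcal E$, where $\mathcal E=\rmi z(S(x)-S^\circ(y))\cG^0$, and
\[\sup_y\int e^{c\kappa|x-y|}|\mathcal E(x,y)|\,dx\leq C\sqrt{\epsilon_0}.\]
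This norm is submultiplicative. A Neumann series gives $\cG=\cG^0(1+\mathcal E)^{-1}$, with $|\cG-\cG^0|\leq C\sqrt{\epsilon_0}\,e^{-c\kappa|x-y|}$.

The adjoint of $\mathcal L_z$ is $-\mathcal L_{\bar z}$. Pairing with the Green function for $\bar z$ shows that $\mathcal L_z$ has no nonzero solution bounded on $\bbr$. It also gives uniqueness and $\cG_{\bar z}(x,y)=-\cG_z(y,x)^\dag$. The matrices $\cG(y+0,y)$ and $-\cG(y-0,y)$ add up to $I$. Their ranges lie in the spaces of values of solutions bounded at $+\infty$ and at $-\infty$, respectively. These spaces intersect trivially, so the two matrices are the complementary projectors onto them. Both spaces are transported by the equation, which gives $R_x$. The rank is read off from $\cG^0$.\qed

The orthogonal projector onto $\ran R$ is $P=R(I+R-R^\dag)^{-1}$. Both projectors are periodic when $S$ is. For two potentials the resolvent identity gives
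\begin{equation}
R_2(x)-R_1(x)=\rmi\varsigma z\int\cG_2(x,y)(S_2-S_1)(y)\,\cG_1(y,x)\,dy,\label{res}
\end{equation}
and elementary algebra gives
\begin{equation}
P_2-P_1=P_1^\perp(R_2-R_1)P_2+\left(P_2^\perp(R_2-R_1)P_1\right)^\dag .\label{PP}
\end{equation}
Comparing $S$ in (\ref{res}) with the constant $S(x)$, and then with a translate, we find
\begin{equation}
|R-E(S)|+|P-E(S)|\leq C\kappa\int e^{-c\kappa|h|}|\Delta_hS(x)|\,dh,\qquad\|\Delta_hP\|_2\leq C\|\Delta_hS\|_2 .\label{est}
\end{equation}
Equation (\ref{PP}) implies
\begin{equation}
P_x=-\rmi zP^\perp SP+\mathrm{h.c.},\qquad|P_x|\leq C\kappa|P-E(S)| .\label{Px}
\end{equation}
The resolvent identity also shows that $R$ and $P$ are Lipschitz in $z$, uniformly in $x$ and $S$, and depend continuously on $S$ in $L^2_\loc$. By (\ref{est}), $R_x\in L^2$. Bootstrapping in the equation for $R$ then gives $R,P\in Z^{s+1}$ for $S\in\cH^s$, with continuous dependence in $H^{s+1}_\loc$.

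\begin{lem}\label{expan}
Let $\phi\in C_c^\infty$ and $\zeta\in\Gamma$, $|\zeta|=1$. As $\kappa\to\infty$, uniformly on tame subsets of $\cH^{s_k}$,
\[\langle R_j(\kappa\zeta),\phi\rangle=\sum_{l=0}^{k-1}(\kappa\zeta)^{-l}\langle R_{j,l},\phi\rangle+o(\kappa^{1-k}).\]
\end{lem}

\pf For each $x$, iterate the resolvent identity $M$ times around the constant potential $S(x)$. The Green function of that potential is a combination of the $\Pi_p(S(x))$ with scalar exponential kernels. Hence each entry of $R(x)-E(S(x))$ is a finite sum of terms
\begin{equation}
\int_{\bbr^m}w(y)\,p(S(x))\prod_{i=1}^m\left(\Delta_{y_i/\kappa}S(x)\right)_{p_iq_i}dy,\qquad1\leq m<M,\label{born}
\end{equation}
and of a remainder bounded by $C\int e^{-c'|y|}|\Delta_{y/\kappa}S(x)|^Mdy$. Here $p$ is a polynomial, and $w$ is independent of $\kappa$ and decays exponentially.

Take $M=2(k-1)$. For $k=2$ the remainder has $L^1(\bbx)$ norm $O(\cN_\kappa)=o(1/\kappa)$. For $k\geq3$ we have $\|\Delta_hS\|_2\leq C|h|$ and $\|\Delta_hS\|_\infty\leq C|h|^{1/2}$, so this norm is $O(\kappa^{-k})$.

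Testing (\ref{born}) against $\phi$ gives $\int w(y)\mathcal I(y/\kappa)\,dy$. By Lemma \ref{corr}, the functions $\mathcal I$ arising from a tame set are bounded in $C^{k-1}(\bbr^m)$ and precompact in $C^{k-1}$ near the origin. Taylor's formula gives an expansion with the required error, whose coefficients are continuous in $S$.

It remains to identify the coefficients. If $S$ is smooth with bounded derivatives, (\ref{born}) gives a pointwise expansion of $R$ to all orders. This expansion satisfies (\ref{form}), so it is $\mathsf R_j$. The general case follows by density.\qed

\begin{lem}\label{time}
Let $S(t)$ be a solution, and let $z$ be admissible for all $S(t)$. Then, in distributions,
\[P_t=\dot P:=-\rmi P^\perp V(z)P+\mathrm{h.c.}\]
\end{lem}

\pf Let $S_1=S(t)$, $S_2=S(t+\tau)$, and let $\phi\in H^{s_k}\cap L^\infty$ have compact support. By (\ref{res}),
\[\langle R_2-R_1,\phi\rangle=\langle S_2-S_1,\Theta_\tau\rangle,\qquad\Theta_\tau(y)=\rmi\varsigma z\int\cG_1(y,x)\phi(x)\cG_2(x,y)\,dx .\]
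The function $\Theta_\tau$ decays exponentially. The jumps of the Green functions give
\[\Theta_\tau'+\rmi z(S_1\Theta_\tau-\Theta_\tau S_2)=\rmi z(R_1\phi-\phi R_2).\]
By bootstrapping, the local $H^{s_k}\cap L^\infty$ norms of $\Theta_\tau$ and $\Theta'_\tau$ decay exponentially, uniformly in $\tau$, and $\Theta'_\tau\to\Theta'_0$ in $H^{s_k}_\loc$. After cutting off and mollifying we may use $\Theta_\tau$ in (\ref{weak}). Identity (\ref{zc}) extends to rough $S$ by density. Therefore
\[\lim_{\tau\to0}\frac{\langle R_2-R_1,\phi\rangle}{\tau}=-\langle F_{k-1},\Theta_0'\rangle=-\frac1z\langle V(z),\Theta_0'+\rmi z[S,\Theta_0]\rangle=\langle-\rmi[V(z),R],\phi\rangle .\]
The same argument applies if $\phi$ depends on $\tau$, has fixed support, and converges boundedly in $H^{s_k}$. We can thus pass to the limit in (\ref{PP}). It remains to note that $P^\perp[V,R]P=P^\perp VP$.\qed

\section{Darboux Transformations and Conserved Quantities}\label{darb}

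For admissible $z$ and $P=P_j(z)$ we introduce
\[\beta_z(\lambda)=\frac{1-\lambda/z}{1-\lambda/\bar z},\qquad G(\lambda)=P^\perp+\beta_z(\lambda)P,\qquad\vartheta_z=2\,\im\frac1z .\]
The matrix $G(\infty)$ is unitary. The Darboux transformation is $\cB_{j,z}S=G(\infty)SG(\infty)^{-1}$. It preserves $\cH^s$ and is continuous in $L^2_\loc$. By (\ref{N}) and (\ref{est}) there is $C_1\geq1$ such that
\begin{equation}
\cN_\kappa(\cB_{j,z}S)\leq C_1\cN_\kappa(S)\quad\mbox{for all }\kappa>0.\label{C1}
\end{equation}

\begin{lem}\label{dar}
The map $\tilde S=\cB_{j,z}S$ has the following properties.
\begin{itemize}
\item[(i)] $\tilde S=S+\vartheta_zP_x$.
\item[(ii)] If $\lambda\neq z,\bar z$ is admissible for $S$ and $\tilde S$, then $\ran R_i(\lambda;\tilde S)=G(\lambda)\,\ran R_i(\lambda;S)$ for every $i$.
\item[(iii)] Under the assumptions of Lemma \ref{time}, $\tilde S(t)$ satisfies (\ref{weak}).
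\end{itemize}
\end{lem}

\pf Let $V$ be any polynomial in $\lambda$ with Hermitian coefficients and $V(0)=0$. Define $\dot P$ as in Lemma \ref{time}, and put
\[\tilde V=\rmi(\beta_z-1)\dot PG^{-1}+GVG^{-1}.\]
The diagonal blocks of $\tilde V$ with respect to $P$ are those of $V$. The other two are
\[\beta_z^{-1}P^\perp\left[V(\lambda)-V(z)+\beta_zV(z)\right]P,\qquad P\left[V(\bar z)+\beta_z(V(\lambda)-V(\bar z))\right]P^\perp ,\]
and they have no poles. So $\tilde V$ is a polynomial. Since $\beta_z'(0)=-\rmi\vartheta_z$, it satisfies
\begin{equation}
\tilde V(0)=0,\qquad\tilde V'(0)=V'(0)+\vartheta_z\dot P,\qquad\tilde V=GVG^{-1}+O(1)\quad(\lambda\to\infty).\label{alg}
\end{equation}

First take $V=\lambda S$. Then $\dot P=P_x$ by (\ref{Px}), and (\ref{alg}) gives $\tilde V=\lambda\tilde S$ and (i). Thus $\psi\mapsto G\psi$ intertwines the linear problems of $S$ and $\tilde S$. Since $G$ and $G^{-1}$ are bounded in $x$, (ii) follows from Lemma \ref{dich}.

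Next let $S$ be smooth and let $V$ be as in Theorem \ref{formal}. Uniqueness in (\ref{form}) gives $F(\tilde S)=GF(S)G^{-1}$ as formal series. By (\ref{alg}), $\tilde V$ is the polynomial $V$ of $\tilde S$. Comparing the coefficients of $\lambda$, we get
\[F_{k-1}(\tilde S)=F_{k-1}(S)+\vartheta_z\dot P .\]
This identity extends to $\cH^{s_k}$ by density. With (i) and Lemma \ref{time} it proves (iii).\qed

We now define
\[\rho_j(x;\lambda)=\tr S\left(E_j(S)-P_j(\lambda)\right),\qquad\alpha(\kappa;S)=\sum_j\sum_\pm\int_\bbx\rho_j(x;\pm\rmi\kappa)\,dx .\]

\begin{lem}\label{cons}
Let $\rmi\kappa$ be admissible. Then $\rho_j\simeq|E_j-P_j|^2$ and $C_2^{-1}\cN_\kappa\leq\alpha(\kappa)\leq C_2\cN_\kappa$, with constants depending only on $\cO$. If $\re z\neq0$ and $\rmi\kappa$ is also admissible for $\cB_{j,z}S$, then $\alpha(\kappa;\cB_{j,z}S)=\alpha(\kappa;S)$.
\end{lem}

\pf The projectors $E_j$ and $P_j$ have equal rank, so $\rho_j=\tr\left(|S-\nu_j|(E_j-P_j)^2\right)$. The upper bound follows from (\ref{est}). For the lower bound, (\ref{Px}) gives
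\[\cN_\kappa(E_j)^{1/2}\leq\|E_j-P_j\|_2+\kappa^{-1}\|\partial_xP_j\|_2\leq C\|E_j-P_j\|_2,\]
and $S$ is a linear combination of $I$ and the $E_j$.

Let $\lambda=\pm\rmi\kappa$, and let the columns of $\Psi$ be solutions of $L(\lambda)\psi=0$ forming a basis of $\ran R_i(\lambda)$. Then
\begin{equation}
\partial_x\log\det(\Psi^\dag\Psi)=2\,\im\lambda\;\tr(SP_i).\label{vol}
\end{equation}
Apply this also to $G\Psi$. Since $\tr SE_i(S)$ is constant on $\cO$, we obtain
\[2\,\im\lambda\,(\rho_i-\tilde\rho_i)=\partial_x\log\det\left(P_i^\perp+P_iG^\dag GP_i\right).\]
On $\bbt$ the right-hand side has integral zero. On $\bbr$ the differences $P_i(\lambda)-E_i$ and $P_j(z)-E_j$ lie in $L^2$, so both tend to zero along some sequences $x\to\pm\infty$. Along either sequence the determinant tends to $|\beta_z(\lambda)|^{2\min(r_i,r_j)}$. The integral vanishes again.\qed

To control higher norms we pass to the canonical gauge.

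\begin{lem}\label{high}
Let $s\geq1$, let $K_0\subset\cH^s$ be tame, and let $K_1\subset\cH^s$ be bounded in $\cH^1$. Suppose that for each $S\in K_1$ there is $S_0\in K_0$ with $\alpha(\kappa;S)=\alpha(\kappa;S_0)$ for all $\kappa\geq\kappa_0$, where $\kappa_0$ is fixed. Then $K_1$ is tame in $\cH^s$.
\end{lem}

\pf Put $\sigma=s-1$. Solve $g_x=\sum_p(\Pi_p)_x\Pi_p\,g$ with $g(0)$ unitary and $S(0)=g(0)\Sigma g(0)^\dag$. Then $S=g\Sigma g^\dag$, and $Q=g^\dag g_x$ has zero diagonal blocks. On $\bbt$ we make $g$ periodic by a factor $e^{-xD}$, where $D$ is a bounded skew-Hermitian constant commuting with $\Sigma$. The diagonal blocks of $Q$ then form the constant $-D$.

Bootstrapping in the equation for $g$ shows that a bound on either $S_x$ or $Q$ in $H^\sigma$ bounds $g$ in $Z^{\sigma+1}$. So $g$ is a multiplier of both $H^\sigma$ and $H^{\sigma+1}$. Since $S_x=g[Q,\Sigma]g^\dag$, tameness is equivalent to the $Q$ being bounded in $H^\sigma$ with uniformly small Fourier tails. The norms $\|Q\|_2$ are bounded, and the constants below may depend on this bound.

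Take $\lambda=\pm\rmi\kappa$ in (\ref{ric}) and solve by a power series $Y=\sum_mY_m$ in $Q$. Each iteration applies a multiplier $(\pm e\kappa+\rmi\xi)^{-1}$, where $e$ is a positive difference of eigenvalues. Its $L^\infty$ norm is $O(\kappa^{-1})$ and its $L^2$ norm is $O(\kappa^{-1/2})$. Young's inequality and induction give
\begin{equation}
\|\hat Y_m\|_{L^1}+\kappa^{1/2}\|\hat Y_m\|_{L^2}\leq\left(C\kappa^{-1/2}\|Q\|_2\right)^m .\label{Ym}
\end{equation}
For large $\kappa$ the series converges. The solutions on the graph of $Y$ have the growth described in Lemma \ref{dich}, so this graph represents $\ran R_j$. Now (\ref{vol}) gives
\[\int_\bbx\rho_j(x;\pm\rmi\kappa)\,dx=(\pm\kappa)^{-1}\,\re\int_\bbx\tr(Q_{+-}Y)\,dx .\]
Hence $\alpha=\sum_{m\geq2}\alpha_m$, with $\alpha_m$ of degree $m$ in $Q$. The term $\alpha_2$ is a positive combination of the integrals
\[\int\frac{e\,|\hat Q_{pq}|^2}{e^2\kappa^2+\xi^2}\,d\xi\]
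over the entries outside the diagonal blocks. In general $\alpha_m$ is a sum of real parts of multilinear Fourier integrals over $\xi_1+\dots+\xi_m=0$, with symbols
\[\mathfrak m=\sum_\pm(\pm\kappa)^{-1}\prod_{l=1}^{m-1}(\pm e_l\kappa+\rmi\eta_l)^{-1}.\]
Each $\eta_l$ is a sum of some of the $\xi_i$. The proof of (\ref{Ym}) bounds such an integral by $C^m\kappa^{-1-m/2}$ times the product of the $L^2$ norms. This remains true when the factors of $\mathfrak m$ are replaced by their moduli.

Let $M=\lceil4s\rceil$. Define constants $c_p$ and a difference operator $\cD$ by
\[\sum_{p=0}^M\frac{c_p}{4^pu+v}=\frac{v^M}{\prod_{p=0}^M(4^pu+v)},\qquad\cD\alpha(\kappa)=\sum_{p=0}^Mc_p\,\alpha(2^p\kappa).\]
Expanding in $v/u$ shows that $\cD$ annihilates $\kappa^{-2},\kappa^{-4},\dots,\kappa^{-2M}$. Let $\xi_*=\max|\xi_i|$ and $3\leq m\leq M$. The symbol $\mathfrak m$ is even in $\kappa$. Expanding it in $1/\kappa$ when $\xi_*\ll\kappa$, we find
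\[|\cD\mathfrak m|\leq C\kappa^{-1}\prod_l(\kappa+|\eta_l|)^{-1}\,\min(1,\xi_*/\kappa)^{2M+2-m}.\]
The two largest frequencies are comparable, so the last factor is at most $C\kappa^{-2\sigma}\sum_{i\neq i'}|\xi_i\xi_{i'}|^\sigma$. Thus $|\cD\alpha_m|\leq C\kappa^{-1-m/2-2\sigma}\|Q\|_{H^\sigma}^2$. For $m>M$ we sum the bound that follows from (\ref{Ym}). Altogether,
\[|\cD\alpha-\cD\alpha_2|\leq C\kappa^{-2s-1/2}\left(1+\|Q\|_{H^\sigma}^2\right).\]
On the other hand, the definition of $\cD$ gives
\[\int_\Lambda^\infty\kappa^{2s-1}\cD\alpha_2\,d\kappa\simeq T_\Lambda(Q):=\int|\xi|^{2\sigma}\min(1,|\xi|/\Lambda)^{2M+2-2s}|\hat Q|^2d\xi .\]
Let $Q$ and $Q_0$ correspond to $S$ and $S_0$. For large $\Lambda$ we conclude that
\[T_\Lambda(Q)\leq CT_\Lambda(Q_0)+C\Lambda^{-1/2}\left(1+\|Q\|_{H^\sigma}^2+\|Q_0\|_{H^\sigma}^2\right).\]
Since $\|Q\|_{H^\sigma}^2\leq C(T_\Lambda(Q)+\Lambda^{2\sigma})$, one sufficiently large $\Lambda$ gives a uniform bound in $H^\sigma$. Letting $\Lambda\to\infty$ then gives uniformly small tails.\qed

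\begin{lem}\label{inv}
Every tame set $K_0\subset\cH^s$, $s\geq1/2$, lies in a tame set $K$ that is closed in $L^2_\loc$ and has the following property for some $\kappa_0$. Every $z\in\Gamma$ with $|z|\geq\kappa_0$ is admissible on $K$. If also $\re z\neq0$, then $\cB_{j,z}$ maps $K$ into itself and preserves $\alpha(\kappa)$ for all $\kappa\geq\kappa_0$.
\end{lem}

\pf Choose $\kappa_0$ so that $\kappa\cN_\kappa\leq\epsilon_0/(2C_1C_2^2)$ on $K_0$ for $\kappa\geq\kappa_0$. Let $S$ be obtained from $S_0\in K_0$ by finitely many of these transformations. We claim that
\[\alpha(\kappa;S)=\alpha(\kappa;S_0),\qquad\cN_\kappa(S)\leq C_2^2\cN_\kappa(S_0),\qquad\kappa\geq\kappa_0 .\]
Indeed, if this holds for $S$, then (\ref{C1}) keeps $\rmi\kappa$ admissible for the next iterate. Lemma \ref{cons} then gives both statements for that iterate.

For $s<1$ the iterates form a tame set, because
\[\int_\Lambda^\infty\kappa^{2s-1}\cN_\kappa\,d\kappa\simeq\int(\Lambda^2+\xi^2)^{s-1}|\widehat{S_x}|^2d\xi .\]
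For $s\geq1$ they are bounded in $\cH^1$, since $\|S_x\|_2^2=\lim\kappa^2\cN_\kappa$, and Lemma \ref{high} applies. Let $K$ be their closure. Fatou's lemma gives admissibility on $K$, and the continuity of $\cB_{j,z}$ gives invariance.\qed

\section{Global Well-Posedness}\label{gwp}

\begin{theo}\label{main}
Let $\bbx=\bbr$ or $\bbt$, let $\cO$ and the real function $f$ be arbitrary, and let $k\geq2$ and $s\geq(k-1)/2$.
\begin{itemize}
\item[(i)] For every $S_0\in\cH^s$, equation (\ref{flow}) has a solution $S\in C(\bbr;\cH^s)$ with $S(0)=S_0$.
\item[(ii)] On any time interval containing $0$ it is the only solution with this initial value in the sense of Definition \ref{sol}. In particular, it is the only distributional solution that is continuous in $\cH^{(k-1)/2}$.
\item[(iii)] The map $(t,S_0)\mapsto S(t)$ is continuous from $\bbr\times\cH^s$ to $\cH^s$. The orbits of a tame set form a tame set, and $\alpha(\kappa)$ is conserved for large $\kappa$.
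\item[(iv)] Any two flows of the hierarchy commute on the spaces $\cH^s$ where both are defined.
\end{itemize}
In particular, the Hermitian GHF (\ref{ghf}) is globally and unconditionally well posed in $\cH^s$ for all $s\geq1/2$ and all real $a,b$.
\end{theo}

\pf Let $K$ be a set as in Lemma \ref{inv}. It is compact in $H^s_\loc$. We start with an approximation property. Given $\eta>0$ and finitely many $\phi\in C_c^\infty$, we claim that for all small $|\tau|$ there is a finite product $\cC_\tau:K\to K$ of Darboux transformations with
\begin{equation}
\left|\langle\cC_\tau S-S,\phi\rangle+\tau\langle F_{k-1}(S),\phi_x\rangle\right|\leq\eta|\tau|,\qquad S\in K.\label{step}
\end{equation}

Fix $j$, a complex number $\gamma\neq0$, and $z$ in the interior of $\Gamma$ with $|z|>\kappa_0$ and $\re z\neq0$. Define $w$ by $1/w=1/z+\rmi\gamma\tau$. Let $R,P$ be the projectors of $S$ at $z$, and put $P_1=P_j(w;S)$ and $P_2=P_j(\bar z;\cB_{j,w}S)$. Then $P_1=P+O(\tau)$.

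The range of $R(\bar z)=R^\dag$ is the graph of $R^\dag-P$ over $\ran P$. It is therefore the graph of $R^\dag-P+O(\tau)$ over $\ran P_1$. By Lemma \ref{dar}(ii), $\ran P_2$ is obtained by multiplying this graph operator by
\[\frac1{\beta_w(\bar z)}=-\frac{\bar\gamma\tau}{\vartheta_z+\gamma\tau}.\]
Hence $P_2=P_1-\tau\vartheta_z^{-1}\left(\gamma(R-P)+\mathrm{h.c.}\right)+O(\tau^2)$. We also have $\vartheta_w=\vartheta_z+2\tau\,\re\gamma$ and $\vartheta_{\bar z}=-\vartheta_z$. So Lemma \ref{dar}(i) gives
\begin{equation}
\cB_{j,\bar z}\cB_{j,w}S=S+\partial_x(\vartheta_wP_1-\vartheta_zP_2)=S+\tau\,\partial_x\left(\gamma R+\bar\gamma R^\dag+O(\tau)\right),\label{pair}
\end{equation}
where the error is uniform in $x$ and in $S\in K$.

Choose distinct points $\zeta_1,\dots,\zeta_k$ on the unit circle with arguments in $(\pi/4,\pi/2)$. Solve the Vandermonde system $\sum_p\gamma_p\zeta_p^{-l}=\frac12\delta_{l,k-1}$, $0\leq l\leq k-1$. By Lemma \ref{expan},
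\[\sum_{j,p}f_j\gamma_p\kappa^{k-1}R_j(\kappa\zeta_p)+\mathrm{h.c.}\longrightarrow F_{k-1}\qquad(\kappa\to\infty)\]
in distributions, uniformly on $K$. Fix $\kappa$ so large that the error against each $\phi_x$ is below $\eta/2$. Let $\cC_\tau$ be the product of the maps (\ref{pair}) with $z=\kappa\zeta_p$ and $\gamma=f_j\gamma_p\kappa^{k-1}$, omitting those with $\gamma=0$. Each factor tends uniformly to the identity on $K$, and $R_j$ is uniformly continuous on $K$. This proves (\ref{step}).

\emph{Uniqueness.} Here we take $s=s_k$. Consider solutions on $[0,t]$ whose ranges lie in $K$; by Lemma \ref{inv} we may assume this of any two given solutions. By (\ref{weak}), all such solutions share a modulus of continuity in distributions, hence in $K$. The function $\langle F_{k-1},\phi_x\rangle$ is uniformly continuous on $K$. So for small $\tau$ every such solution $U$ satisfies
\[|\langle U(t'+\tau)-\cC_\tau U(t'),\phi\rangle|\leq2\eta|\tau| .\]
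Let $S$ be one of them and $\tau=t/m$. By Lemma \ref{dar}(iii), $U=\cC_\tau^{m-i-1}S$ is again such a solution. Use the last estimate for it at $t'=i\tau$, and sum over $0\leq i<m$. The sum telescopes, and for large $m$ we get
\begin{equation}
\left|\langle S(t)-\cC_{t/m}^mS(0),\phi\rangle\right|\leq2\eta|t| .\label{prod}
\end{equation}
The map $\cC_{t/m}$ does not depend on the solution. As $\eta$ and $\phi$ are arbitrary, $S(0)$ determines $S(t)$. Negative times are treated in the same way.

\emph{Existence.} Let $S_0\in K$, and choose a countable dense family of test functions. Take $\tau_m\to0$ such that (\ref{step}) holds at $\tau=\pm\tau_m$, with $\eta=1/m$, for the first $m$ of them. Put
\[S_m(t)=\cC_{\pm\tau_m}^{\lfloor|t|/\tau_m\rfloor}S_0,\qquad\pm t\geq0 .\]
These functions take values in $K$ and are asymptotically equicontinuous by (\ref{step}). A subsequence converges, locally uniformly in time, to a continuous $S:\bbr\to K$. Summing (\ref{step}) and passing to the limit gives (\ref{weak}).

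By (\ref{prod}), $S(t)$ is a limit of Darboux transforms of $S_0$. Lemma \ref{inv} and Fatou's lemma give $\alpha(\kappa;S(t))\leq\alpha(\kappa;S_0)$ for $\kappa\geq\kappa_0$. Exchanging the two times gives equality.

\emph{Continuity.} Let $S_0^{(m)}\to S_0$ in $\cH^s$ and $t_m\to t$. The data form a tame set. Compactness and uniqueness imply $S^{(m)}(t_m)\to S(t)$ in $H^s_\loc$, which settles the periodic case.

On $\bbr$, fix $\kappa\geq\kappa_0$. By (\ref{est}), the densities $\rho_j$ of the data have uniformly small spatial tails, so $\alpha(\kappa;S_0^{(m)})\to\alpha(\kappa;S_0)$. By conservation,
\[\alpha(\kappa;S^{(m)}(t_m))\to\alpha(\kappa;S(t)).\]
The densities are nonnegative and converge in $L^1_\loc$, so their tails at the times $t_m$ are uniformly small too. By Lemma \ref{cons} and (\ref{Px}), both $E_j-P_j$ and $\partial_xP_j$ converge in $L^2(\bbr)$. Hence $\partial_xS^{(m)}(t_m)$ converges in $H^{-1}(\bbr)$, and tameness improves this to $H^{s-1}(\bbr)$.

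\emph{Commutativity.} By Lemma \ref{dar}(iii) and uniqueness, each flow commutes with the Darboux transformations on $K$. It is continuous on $K$, and by (\ref{prod}) any other flow is a uniform limit of products of these transformations.\qed

\section{Reductions and Sharpness}\label{red}

By uniqueness, a symmetry of the equation that fixes the initial value fixes the solution. Theorem \ref{main} therefore restricts to the following reductions from \cite{v1}. In the first two examples the spectrum, with multiplicities, is symmetric about zero.

\begin{ex}{\bf (Cartan reduction)}

Let $C=\mathrm{diag}(-I_m,I_{n-m})$ and $f(-\mu)=(-1)^kf(\mu)$. Uniqueness in (\ref{form}) shows that $S\mapsto-CSC$ is a symmetry of (\ref{flow}). So the constraint $CSC=-S$ is preserved. For GHF with $a=0$, $b=1$, $n=3$ and $m=1$ we obtain the system of \cite{gmv},
\[\rmi\mathbf u_t+\left(\mathbf u_x-(\mathbf u^\dag\mathbf u_x)\mathbf u\right)_x=0,\qquad\mathbf u\in\mathbb C^2,\quad|\mathbf u|=1 .\]
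It is globally well posed for $s\geq1/2$, and on $\bbt$ this is optimal. Indeed, it has the solutions
\[\mathbf u=\left(\sqrt{1-1/N}\,e^{\rmi(x-\omega_1t)},\;N^{-1/2}e^{\rmi(Nx-\omega_Nt)}\right),\qquad\omega_l=l^2-(2-1/N)\,l .\]
For $s<1/2$ their data converge in $H^s$ to the stationary solution $(e^{\rmi x},0)$, while the solutions converge to $(e^{\rmi(x+t)},0)$.
\end{ex}

\begin{ex}{\bf (Orthogonal and symplectic reductions)}

Let $W=\pm W^T$ be unitary and let $f$ be odd. Then $S\mapsto-W^{-1}S^TW$ is a symmetry, so the constraint $S^TW+WS=0$ is preserved. For GHF this is the case $b=0$.
\end{ex}

\begin{ex}\label{su2}{\bf (Reduction to the sphere)}

Suppose that $f(\mu_p)\neq f(\mu_q)$. Let $S$ be the direct sum of a constant matrix and the block $\frac12(\mu_p+\mu_q)I_2+\frac12(\mu_p-\mu_q)\,\mathbf s\cdot\boldsymbol\sigma$. Here $\mathbf s$ is a unit vector and $\boldsymbol\sigma$ denotes the Pauli matrices. After multiplying time by $(f(\mu_p)-f(\mu_q))/(\mu_p-\mu_q)^k$, equation (\ref{flow}) becomes
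\begin{equation}
\mathbf s_t=\partial_x\mathbf F_{k-1},\qquad\mathbf F_x=\lambda\,\mathbf s\times\mathbf F,\quad\mathbf F\cdot\mathbf F=1,\quad\mathbf F_0=\mathbf s .\label{sph}
\end{equation}
\end{ex}

We use this reduction to prove sharpness. The solutions below are Kida's \cite{kida}, and Jerrard and Smets \cite{js} used them in a similar way for $k=2$.

\begin{theo}\label{sharp}
Let $\bbx=\bbt$, $k\geq2$ and $t\neq0$, and let $f$ be nonconstant. There are smooth solutions $S^{(m)}$ and $S$ of (\ref{flow}) such that $S^{(m)}(0)\to S(0)$ in $H^s$ for every $s<(k-1)/2$, but $S^{(m)}(t)$ does not converge to $S(t)$ even in distributions.
\end{theo}

\pf By Example \ref{su2} it is enough to treat (\ref{sph}). For small $\epsilon,\theta$ and $y=x/\epsilon$, consider the top
\[\mathbf s_y=\mathbf s\times\mathbf m,\qquad\mathbf m_y=\epsilon\,\mathbf s\times\mathbf e_3,\qquad\mathbf s(0)=\mathbf e_1,\quad\mathbf m(0)=(-1,\theta,-\epsilon).\]
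Write $u=\mathbf s\cdot\mathbf e_3$. The first integrals are $\mathbf s\cdot\mathbf m=-1$, $\mathbf m\cdot\mathbf e_3=-\epsilon$ and $|\mathbf m|^2+2\epsilon u=h:=1+\epsilon^2+\theta^2$. With $w=1/(\epsilon\lambda)$, one checks that
\[\mathbf F=\left(\mathbf s+w\mathbf m+\epsilon w^2\mathbf e_3\right)\sum_l\gamma_lw^l,\qquad\sum_l\gamma_lw^l=\left[(1-w)^2(1+\epsilon^2w^2)+\theta^2w^2\right]^{-1/2}.\]
Thus
\[\partial_x\mathbf F_{k-1}=\epsilon^{1-k}\left(\gamma_{k-1}\mathbf s_x+\gamma_{k-2}\,\mathbf s\times\mathbf e_3\right).\]
So this profile evolves under (\ref{sph}) by a translation and a rotation about $\mathbf e_3$.

The height $u$ and the azimuth $\chi$ of $\mathbf s$ satisfy
\[u_{yy}=-hu+3\epsilon u^2,\qquad u(0)=0,\quad u_y(0)=\theta,\qquad\chi_y=\frac{\epsilon-u}{1-u^2}.\]
The function $u/\theta$ is periodic in $y$, and its period $T$ is analytic in $(\epsilon,\theta)$, with $T(0,0)=2\pi$. Denote the mean over a period by $[\,\cdot\,]$. The mean precession rate $\omega=\epsilon^{-1}[\chi_y]$ is analytic too, because $[\chi_y]=0$ at $\epsilon=0$. It is even in $\theta$, by the reflection $y\mapsto-y$. Averaging the equation for $u$ gives $h[u]=3\epsilon[u^2]$. Therefore
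\[\omega=1+(1-3/h)[u^2]+O(\theta^3)=1-\theta^2(1+o(1)),\qquad(\epsilon,\theta)\to0 .\]

The azimuth of the solution at time $t$ is $\omega x+\Omega t+O(\theta)$, where
\[\Omega=\epsilon^{1-k}(\gamma_{k-1}\omega-\gamma_{k-2}).\]
At $\theta=0$ the solution is a rotating great circle. Its frequency $\Omega_0$ is the coefficient of $w^{k-1}$ in $(1+w^2)^{-1/2}$ and does not depend on $\epsilon$. At $\epsilon=0$ we have $\gamma_l=1-\frac12\binom l2\theta^2+O(\theta^4)$. By analyticity and evenness,
\[\Omega=\Omega_0-\epsilon^{1-k}\theta^2\left(\frac k2+o(1)\right).\]
Set $\theta^2=\beta\epsilon^{k-1}$, where $\beta>0$ and $k\beta t/2\notin2\pi\mathbb Z$. Then $\Omega\to\Omega_0-k\beta/2$ as $\epsilon\to0$.

The number $2\pi/(\epsilon\omega T)$ depends continuously on $\epsilon$ and tends to infinity. It is therefore an integer along some sequence $\epsilon_m\to0$, and for these values $\mathbf s$ has period $2\pi/\omega$ in $x$. The rescaled solutions $\mathbf s(x/\omega,t/\omega^k)$ are $2\pi$-periodic.

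Both $u$ and $\chi-\omega x$ are $O(\theta)$, together with each of their $y$-derivatives. So the data differ from $(\cos x,\sin x,0)$ by $O(\theta\epsilon^{-s})$ in $H^s$, $s\geq0$. This tends to zero for $s<(k-1)/2$. At time $t$, however, the solutions converge uniformly to the circle with phase $(\Omega_0-k\beta/2)t$ instead of $\Omega_0t$.\qed

\section{Conclusion}\label{concl}

We have shown that the Hermitian GHF has a unique global flow down to the scaling-critical regularity $H^{1/2}$, for all real values of its parameters. The same holds for the flow of order $k$ on any flag manifold in $H^{(k-1)/2}$. Estimate (\ref{prod}) represents every solution as a limit of Darboux transforms of its initial value. On the circle the exponent $(k-1)/2$ is optimal for every nontrivial flow.

We do not claim optimality on the line, where the flows may extend continuously to rougher data. The indefinite pseudo-Hermitian reductions and the nonlocal reductions of \cite{v1} are not covered, since our estimates rely on $S$ being Hermitian.

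\begin{thebibliography}{99}
\bibitem{bltv} Banica, V., Luc\`a, R., Tzvetkov, N., Vega, L., On Low Regularity Well-Posedness of the Binormal Flow, arXiv:2505.23284.
\bibitem{bn} Brezis, H., Nirenberg, L., Degree Theory and BMO I, {\it Selecta Math.} {\bf 1} (1995) 197--263.
\bibitem{csu} Chang, N.-H., Shatah, J., Uhlenbeck, K., Schr\"odinger Maps, {\it Comm. Pure Appl. Math.} {\bf 53} (2000) 590--602.
\bibitem{cet} Chousionis, V., Erdo\u{g}an, M. B., Tzirakis, N., Fractal Solutions of Linear and Nonlinear Dispersive Partial Differential Equations, {\it Proc. London Math. Soc.} {\bf 110} (2015) 543--564.
\bibitem{cop} Coppel, W. A., {\it Dichotomies in Stability Theory}, Springer, Berlin, 1978.
\bibitem{gl} G\'erard, P., Lenzmann, E., The Half-Wave Maps Equation on $\bbt$: Global Well-Posedness in $H^{1/2}$ and Almost Periodicity, arXiv:2602.20895.
\bibitem{gmv} Gerdjikov, V., Mikhailov, A., Valchev, T., Reductions of Integrable Equations on A.III-type Symmetric Spaces, {\it J. Phys. A} {\bf 43} (2010) 434015.
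\bibitem{hkv} Harrop-Griffiths, B., Killip, R., Vi\c{s}an, M., Sharp Well-Posedness for the Cubic NLS and mKdV in $H^s(\bbr)$, {\it Forum Math. Pi} {\bf 12} (2024) e6.
\bibitem{hof} Hoffmann, T., Discrete Hashimoto Surfaces and a Doubly Discrete Smokering Flow, arXiv:math/0007150.
\bibitem{js} Jerrard, R., Smets, D., On Schr\"odinger Maps from $T^1$ to $S^2$, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 45} (2012) 637--680.
\bibitem{kida} Kida, S., A Vortex Filament Moving Without Change of Form, {\it J. Fluid Mech.} {\bf 112} (1981) 397--409.
\bibitem{kv} Killip, R., Vi\c{s}an, M., KdV is Well-Posed in $H^{-1}$, {\it Ann. of Math.} {\bf 190} (2019) 249--305.
\bibitem{kvz} Killip, R., Vi\c{s}an, M., Zhang, X., Low Regularity Conservation Laws for Integrable PDE, {\it Geom. Funct. Anal.} {\bf 28} (2018) 1062--1090.
\bibitem{kt} Koch, H., Tataru, D., Conserved Energies for the Cubic NLS in 1-d, arXiv:1607.02534.
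\bibitem{ono} Onodera, E., Local Existence of a Fourth Order Dispersive Curve Flow on Locally Hermitian Symmetric Spaces and the Application, arXiv:1606.04664.
\bibitem{psw} Pinkall, U., Springborn, B., Weissmann, S., A New Doubly Discrete Analogue of Smoke Ring Flow and the Real Time Simulation of Fluid Flow, arXiv:0708.0979.
\bibitem{rrs} Rodnianski, I., Rubinstein, Y., Staffilani, G., On the Global Well-Posedness of the One-Dimensional Schr\"odinger Map Flow, {\it Anal. PDE} {\bf 2} (2009) 187--209.
\bibitem{rs} Runst, T., Sickel, W., {\it Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations}, de Gruyter, Berlin, 1996.
\bibitem{ssb} Sulem, P.-L., Sulem, C., Bardos, C., On the Continuous Limit for a System of Classical Spins, {\it Commun. Math. Phys.} {\bf 107} (1986) 431--454.
\bibitem{tt} Terng, C.-L., Thorbergsson, G., Completely Integrable Curve Flows on Adjoint Orbits, arXiv:math/0108154.
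\bibitem{tu} Terng, C.-L., Uhlenbeck, K., Schr\"odinger Flows on Grassmannians, arXiv:math/9901086.
\bibitem{v1} Valchev, T., A Generic Nonlinear Evolution Equation of Magnetic Type I. Reductions, arXiv:2302.05551.
\bibitem{v2} Valchev, T., A Generic Nonlinear Evolution Equation of Magnetic Type II. Particular Solutions, arXiv:2403.18165.
\bibitem{v3} Valchev, T., On a S-Integrable Nonlinear Evolution Equation with an Additional Algebraic Constraint, arXiv:2611.11915.
\bibitem{zs} Zakharov, V., Shabat, A., Integration of Nonlinear Equations of Mathematical Physics by the Method of Inverse Scattering II, {\it Funct. Anal. Appl.} {\bf 13} (1979) 166--174.
\bibitem{zt} Zakharov, V., Takhtadzhyan, L., Equivalence of the Nonlinear Schr\"odinger Equation and the Equation of a Heisenberg Ferromagnet, {\it Theor. Math. Phys.} {\bf 38} (1979) 17--23.
\end{thebibliography}
\end{document}
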